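\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ddt}{\tfrac{\mathrm{d}}{\mathrm{d}t}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
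\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{Mixing of projective cocycles over the 2D stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the direction of a passive scalar, or of a solution of the linearized vorticity equation, over the stochastic Navier--Stokes flow on the two-dimensional torus. For forcing with a polynomially decaying spectrum, we prove that this projective process has a spectral gap. For smooth forcing, which may act on the eight lowest Fourier modes only, we prove that it has exactly one stationary measure and mixes at a stretched exponential rate. In both cases, and at every viscosity and diffusivity, the top Lyapunov exponent is finite and satisfies the Furstenberg--Khasminskii formula and a central limit theorem. The main step shows that high-frequency states are unstable under degenerate noise. It uses complex-valued controls and a Remez-type inequality.
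\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is about linear equations whose coefficients come from the stochastic Navier--Stokes equations on $\TT^2$,
\begin{equation}\label{eq:sns}
\mathrm{d}w=\big(\nu\Delta w-B(w,w)\big)\ud t+\mathrm{d}W,\qquad W_t=\sum_{k\in\ZZ^2_*}\sigma_ke_kW_k(t).
\end{equation}
Here $\nu>0$, the vorticity $w$ lies in the space $\mH$ of mean-zero $L^2$ functions, and $B(f,g)=(K*f)\cdot\nabla g$ with $K$ the Biot--Savart kernel. The $W_k$ are standard complex Brownian motions, independent up to $W_{-k}=\overline{W_k}$, and $\sigma_k=\sigma_{-k}\ge0$. The linear equations are
\begin{equation}\label{eq:lin}
\partial_t\zeta=\Delta\zeta-L_w\zeta,\qquad L_w\zeta=B(w,\zeta)+\vs B(\zeta,w),
\end{equation}
with $\vs=1$ for linearized Navier--Stokes \textbf{(LNS)} and $\vs=0$ for passive scalar advection \textbf{(PSA)}. Rescaling $t$ and $w$ reduces any positive diffusivity to one, at the price of changing $\nu$ and multiplying the $\sigma_k$ by a constant. With $S_t$ the solution operator of \eqref{eq:lin} and $w$ stationary, the top Lyapunov exponent is
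\[
\lambda_1=\lim_{t\to\infty}t^{-1}\log\|S_t\|_{\mathrm{op}}\in[-\infty,\infty).
\]
It is governed by the projective process $z_t=(w_t,\pi_t)$, $\pi_t=\zeta_t/\|\zeta_t\|$. This is a Markov process on $\mX=\mH\times\Sph$, where $\Sph$ is the unit sphere of $\mH$. We denote its semigroup by $P^t$.

Since $\Sph$ is not compact, $\pi_t$ might escape to high frequencies, and there are flows for which a scalar decays faster than exponentially \cite{Rowan}. Building on \cite{HR}, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} excluded this when every mode is forced with a power-law amplitude. They proved that $\lambda_1>-\infty$ and that $z$ has a stationary measure. They also conjectured a spectral gap, and left open the case of finitely many forced modes. Under the same kind of forcing, the stationary measure was then shown to be unique by Lian, Liu and Lu \cite{LLL} for LNS, and by Punshon-Smith and Rosati \cite{PR} for LNS and PSA. Neither work gives a rate of convergence. For finitely many modes, lower bounds on $\lambda_1$ are known when the velocity itself is white in time \cite{CC,Stacy}. Those proofs apply It\^o's formula to $\zeta$, which has no martingale part in \eqref{eq:lin}.

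We obtain the spectral gap, and we treat degenerate forcing.

\begin{assumption}\label{ass}
One of the following holds.
\begin{itemize}
\item[(D)] $\sigma_k>0$ for the eight modes with $|k|^2\le2$, and $\sigma_k=O(|k|^{-n})$ for every $n$.
\item[(N)] $\sum_k|k|^{18}\sigma_k^2<\infty$, and $\sigma_k\ge c|k|^{-\beta}$ for some $c,\beta>0$ and all $k$.
\end{itemize}
\end{assumption}

Under (D), all other $\sigma_k$ may vanish. Case (N) contains the assumption $\sigma_k\simeq|k|^{-\alpha}$, $\alpha>10$, of \cite{PR}. Let $\mX_\star=H^4\times(\Sph\cap H^1)$, a set that the process enters instantly.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, for both LNS and PSA, the process $z$ has exactly one stationary probability measure $\mu$ on $\mX$. There are $C,c>0$ and $\delta\in(0,1]$ such that
\begin{equation}\label{eq:mixing}
|P^tf(z)-\mu(f)|\le C\big(1+\|w\|_{H^4}+\|\pi\|_{H^1}\big)\,e^{-ct^\delta}\big(\|f\|_\infty+\operatorname{Lip}f\big)
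\end{equation}
for all $z=(w,\pi)\in\mX_\star$, all $t\ge0$ and all bounded Lipschitz $f$ on $\mX$. Under \textup{(N)} one can take $\delta=1$, and $P^1$ has a spectral gap on the weighted H\"older space of Proposition~\ref{prop:gap}.
\end{theorem}

\begin{corollary}\label{cor}
Under Assumption~\ref{ass}, $\lambda_1$ is finite and
\[
\lambda_1=\int_\mX\langle\pi,\Delta\pi-L_w\pi\rangle\ud\mu(w,\pi).
\]
There is $\mathsf v\ge0$ such that, for all $w_0\in\mH$ and $\zeta_0\in\mH\setminus\{0\}$, we have $t^{-1}\log\|\zeta_t\|\to\lambda_1$ almost surely and $t^{-1/2}(\log\|\zeta_t\|-\lambda_1t)\to\mathcal N(0,\mathsf v)$ in law.
\end{corollary}

The natural final statement would be a spectral gap for every forcing covered by Hairer and Mattingly \cite{HM06}. We fall short of it in two ways: under (D) we do not reach $\delta=1$, and we need eight forced modes where four suffice for \eqref{eq:sns} alone. We also make no attempt to track the dependence on the diffusivity.

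The main difficulty is to keep $\pi$ at low frequencies. Non-degenerate noise can carry frequency $N$ to frequency one in a single interaction. With eight modes it takes about $N$ interactions, and the tiny amplitude so transferred must be told apart from what the rest of the flow produces. We do this by allowing complex controls and following the Taylor coefficients of $\zeta$ in the amplitude of the control. These solve a closed parabolic system, whose Dirichlet quotient can be lowered by a short kick. Iterating, we find a very small control under which $\|\zeta\|$ loses only a factor $e^{-o(N^2)}$, and a Remez-type inequality transfers the bound to typical noise. Under (N) the same inequality yields an exponential moment of $\int\|\nabla\pi\|^2\ud t$. The lack of such moments is the obstacle pointed out in \cite{PR}. Analytic dependence on the forcing goes back to \cite{Kuksin}, and is used in \cite{PR} for a zero--one law.

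For the Malliavin matrix we extract Lie brackets pathwise, as in \cite{MP,LLL,PR}. We then take a high-frequency limit of the brackets, which gives a pointwise identity, and conclude by unique continuation. This replaces the analysis of Lie algebras in \cite{LLL,PR} and the study of one-dimensional states in \cite{PR}.

The coupling rests on known ideas. Compensating a compact Jacobian by a Malliavin derivative with dense range is the mechanism of \cite{KNS} and \cite{LLL}. Liu, Lu and Shi \cite{LLS} turned it into a criterion for polynomial mixing. We need sharper rates and give a direct argument, whose last step follows \cite{Harris}. The steering inside the first Fourier shell is taken from \cite{PR}.

\section*{Notation}

The torus carries normalized Lebesgue measure, $\ZZ^2_*=\ZZ^2\setminus\{0\}$, $e_k=e^{ik\cdot x}$ and $k\wedge j=k_1j_2-k_2j_1$. Functions have mean zero, $\|f\|_{H^s}^2=\sum|k|^{2s}|\hat f(k)|^2$ and $\|\cdot\|=\|\cdot\|_{H^0}$. The projection onto the modes $|k|\le M$ is $P_M$. On $\mX$ we use the norm of $\mH\times\mH$ and set $\dist(z,z')=1\wedge\|z-z'\|$. The Cameron--Martin norm of a path $h$ is $|h|$, so $|h|^2=\int\sum_k\sigma_k^{-2}|\partial_t\hat h_t(k)|^2\ud t$. The constants $C,c>0$ may depend on $\nu$ and $(\sigma_k)$, and change from line to line.

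\section{Preliminaries}

Write $L_k=L_{e_k}$. Then $L_ke_j=c(k,j)e_{j+k}$, where
\begin{equation}\label{eq:c}
c(k,j)=(k\wedge j)\big(|k|^{-2}-\vs|j|^{-2}\big),\qquad |c(k,j)|\le\frac{2|j+k|^{1+\vs}}{|k|\,|j|^{\vs}}.
\end{equation}
The bound follows from $|k\wedge j|\le|j+k|\min(|j|,|k|)$. The usual product estimates give
\begin{equation}\label{eq:prod}
\begin{aligned}
\|B(w,\zeta)\|_{H^{s-1}}+\|B(\zeta,w)\|_{H^{s-1}}&\le C\|w\|_{H^1}\|\zeta\|_{H^s},\qquad -2\le s\le1,\\
\|B(w,w)\|_{H^3}&\le C\|w\|_{H^{1/2}}\|w\|_{H^4}.
\end{aligned}
\end{equation}
For the first line, check $s=1$ directly and $s=-2$ by duality, and interpolate.

The noise $W$ is a Wiener process in $H^9$. We solve \eqref{eq:sns} pathwise, through the equation for $w-W$. Let $E$ be the space of $\omega\in C([0,1];H^5)$ with $\omega_0=0$. By standard parabolic theory (see \cite{KS,Kuksin}), the map $(w_0,\zeta_0,\omega)\mapsto(w_1,\zeta_1)$ is $C^1$ from $\mH^2\times E$ to $H^4\times H^1$.

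\subsection{Standing estimates}

For a nonzero, possibly vector-valued function $Z$, put
\[
\Lambda(Z)=\|Z\|_{H^1}^2/\|Z\|^2,\qquad \mD(Z)=\|(\Delta+\Lambda(Z))Z\|/\|Z\|.
\]
These are the mean and the standard deviation of $|j|^2$ under the Fourier mass of $Z$. The first lemma is due to Bardos and Tartar \cite{BT}.

\begin{lemma}\label{lem:dir}
Let $\partial_tZ=\Delta Z+f$, with $0\ne Z_0\in H^1$, $\|f_t\|\le b_t\|Z_t\|_{H^1}$ and $b\in L^2$. Then $Z_t\ne0$, and
\[
\dot\Lambda\le-\mD^2+b^2\Lambda,\qquad \big|\ddt\log\|Z\|+\Lambda\big|\le b\Lambda^{1/2}.
\]
In particular $-2\Lambda-b^2\le\ddt\log\|Z\|\le-\Lambda/2+b^2$.
\end{lemma}
\begin{proof}
While $Z\neq0$ we have $\dot\Lambda=-2\mD^2-2\Re\langle f,(\Delta+\Lambda)Z\rangle/\|Z\|^2$, which gives the first bound. The second is the energy identity. Together they bound $\|Z\|$ from below.
\end{proof}

By \eqref{eq:prod}, the lemma applies to \eqref{eq:lin} with $b=C\|w\|_{H^1}$, also for complex $w$.

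For small $\eta>0$ we have the exponential moments \cite[Lemma 4.10]{HM06}, \cite[\S2.4]{KS}
\begin{equation}\label{eq:energy}
\EE e^{\eta\|w_1\|^2}\le Ce^{\eta e^{-\nu}\|w_0\|^2},\qquad
\EE\exp\Big(\eta\sup_{t\le1}\Big(\|w_t\|^2+\nu\int_0^t\|w\|_{H^1}^2\Big)\Big)\le Ce^{\eta\|w_0\|^2}.
\end{equation}

\begin{lemma}\label{lem:base}
There is $a_0\ge1$ such that for $x\ge1+\|w_0\|^2$, with probability at least $1-Ce^{-cx}$,
\[
\sup_{t\le1}\|w_t\|^2+\int_0^1\|w\|_{H^1}^2\le Cx,\qquad \sup_{t\le1}\|w_t\|_{H^4}\le\|w_0\|_{H^4}+Cx^{a_0},\qquad\|w_1\|_{H^4}\le Cx^{a_0}.
\]
\end{lemma}
\begin{proof}
With this probability the first bound holds, by \eqref{eq:energy}, and $\|W\|_E^2\le x$. Let $v=w-W$. By \eqref{eq:prod} and interpolation, $\|B(w,w)\|_{H^3}\le C\|w\|^{11/10}\|w\|_{H^5}^{9/10}$. Hence $\ddt\|v\|_{H^4}^2+\nu\|v\|_{H^5}^2\le Cx^C$, which gives the second bound. The third follows by comparison, since $\|v\|_{H^5}^2\ge\|v\|_{H^4}^{5/2}\|v\|^{-1/2}$.
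\end{proof}

For a trajectory started in $\mX_\star$, and a large constant $C_\star$, set
\[
Y=C_\star\int_0^1\big(1+\|w_t\|_{H^1}^2+\|\pi_t\|_{H^1}^2\big)\ud t.
\]

\begin{lemma}\label{lem:lip}
Let $z\in\mX_\star$ and $z'\in\mX$ be driven by the same noise, with $\zeta_0=\pi$, $\zeta_0'=\pi'$ and $\rho=\|z-z'\|$. Then $|\log\|\zeta_1\||\le Y/3$. If $e^Y\rho\le1$, then
\[
\|z_1-z_1'\|+\big|\log\|\zeta_1\|-\log\|\zeta_1'\|\big|\le e^Y\rho.
\]
In particular, $\dist(z_1,z_1')\le e^Y\dist(z,z')$ always.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:dir}. The differences $\tilde w=w-w'$ and $\tilde\zeta=\zeta-\zeta'$ satisfy
\[
\ddt\|\tilde w\|^2+\nu\|\tilde w\|_{H^1}^2\le C\|w\|_{H^1}^2\|\tilde w\|^2,\qquad
\ddt\|\tilde\zeta\|^2\le C\|w'\|_{H^1}^2\|\tilde\zeta\|^2+C\|\tilde w\|_{H^1}^2\|\zeta\|^2 .
\]
If $e^Y\rho\le1$, the first inequality gives $\int\|w'\|_{H^1}^2\le2\int\|w\|_{H^1}^2+2$. Gr\"onwall's lemma then gives $\|\tilde w_1\|+\|\tilde\zeta_1\|\le e^{Y/3}\rho$ for $C_\star$ large. Now divide by $\|\zeta_1\|\ge e^{-Y/3}$.
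\end{proof}

\subsection{Analytic dependence on the noise}

For a path $g$ on $[0,T]$, write $\|g\|_*=\|g\|_{L^2([0,T];H^2)}$.

\begin{lemma}\label{lem:holo}
Let $T\le1\le R$ and $\zeta_0\in H^1$. Let $w$ be a real solution driven by a path $\omega$, with $\sup_{[0,T]}\|w\|_{H^1}\le R$, and put $I=\int_0^T\|w\|_{H^1}^2$ and $r=cR^{-1}e^{-CI}$. For complex $g$ with $\|g\|_*<r$, the system driven by $\omega+g$ from the same data has a solution $w^g=w+g+v^g$, $\zeta^g$. The map $g\mapsto(v^g,\zeta^g)\in C([0,T];H^1)^2$ is holomorphic, and
\[
\sup_{[0,T]}\|v^g\|_{H^1}\le1,\qquad\|\zeta^g_T\|\le Ce^{CI}\|\zeta_0\|.
\]
\end{lemma}
\begin{proof}
With $\tilde B(f,g)=B(f,g)+B(g,f)$, the equation for $v$ is
\[
\partial_tv-\nu\Delta v+\tilde B(w,v)=\nu\Delta g-\tilde B(w,g)-B(g,g)-\tilde B(g,v)-B(v,v),\qquad v_0=0.
\]
By \eqref{eq:prod}, the left side has an inverse from $L^2_tL^2+L^1_tH^1$ to $C_tH^1$ of norm at most $Ce^{CI}$. We place $B(g,g)$ in $L^1_tH^1$ and the other terms in $L^2_tL^2$. The right side then has norm at most $C(R\|g\|_*+(\|g\|_*+\|v\|_{C_tH^1})^2)$. So $v^g$ is the fixed point of a contraction on a ball of radius $ce^{-CI}$, which depends polynomially on $g$. The equation for $\zeta^g$ is linear, and its coefficient is holomorphic in $g$ with values in $L^2_tH^1$.
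\end{proof}

The next lemma is a Gaussian form of the classical estimates of Cartan and Remez; compare \cite{NSV}. A norm on a complexified space is always taken invariant under conjugation.

\begin{lemma}\label{lem:remez}
Let $\xi$ be a standard Gaussian vector in a finite-dimensional Euclidean space $(\mG,|\cdot|)$, and let $[\cdot]$ be a norm on $\mG_\CC$ with $|g|\le K[g]$. Let $\varrho\ge200$, and let $F$ be holomorphic on $\{[g]<\varrho\}$, with values in the unit ball of a Hilbert space. Suppose that $\|F(g_0)\|\ge e^{-L}$ for some $L\ge1$ and some $g_0\in\mG_\CC$ with $|g_0|,[g_0]\le1$. Then, with absolute constants,
\[
\PP\big([\xi]\le1,\ \|F(\xi)\|\le e^{-CL-y}\big)\le C\sqrt K\exp(-cy\log\varrho/L),\qquad y>0.
\]
\end{lemma}
\begin{proof}
We first show the following. If $f$ is holomorphic on $\{|s|<\varrho'\}$ with $\varrho'\ge64$, $\|f\|\le1$ and $\|f(0)\|\ge e^{-L}$, then on any line segment in $\{|s|\le4\}$
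\begin{equation}\label{eq:cartan}
\operatorname{length}\{s:\|f(s)\|<e^{-6L-y}\}\le4\exp\big(-y\log\varrho'/(2L)\big).
\end{equation}
Pairing with $f(0)/\|f(0)\|$, we may take $f$ scalar. Let $s_1,\dots,s_p$ be its zeros in $|s|\le8$. By Jensen's formula, $p\le L/\log(\varrho'/8)\le2L/\log\varrho'$. Divide $f$ by the Blaschke product of these zeros for the disc of radius $\varrho'$. By Harnack's inequality, the quotient has modulus at least $e^{-3L}$ on $|s|\le4$. The Blaschke product has modulus at least $(2\varrho')^{-p}\prod|s-s_i|\ge e^{-3L}\prod|s-s_i|$. By P\'olya's inequality, $\{\prod|s-s_i|\le e^{-y}\}$ meets a line in length at most $4e^{-y/p}$. This proves \eqref{eq:cartan}.

Apply \eqref{eq:cartan} to $F(g_0+s\,\Im g_0)$ on the segment $-i+[-1,1]$, with $y=L$. We obtain a real $g_1$ with $|g_1|,[g_1]\le2$ and $\|F(g_1)\|\ge e^{-7L}$. Now write $\xi=|\xi|\theta$. The radius is independent of $\theta$ and has density at most one, and $[\theta]\ge1/K$. Let $\mathcal B=\{g:[g]\le1,\ \|F(g)\|<e^{-42L-y}\}$. Applying \eqref{eq:cartan} to $F(g_1+s\theta/[\theta])$ on $[0,3]$ gives $\PP(g_1+\xi\in\mathcal B)\le4K\exp(-cy\log\varrho/L)$. Finally, $\PP(\xi\in\mathcal B)\le e^{|g_1|^2/2}\,\PP(g_1+\xi\in\mathcal B)^{1/2}$ by Cauchy--Schwarz.
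\end{proof}

\section{High-frequency instability}

With $a_0$ from Lemma~\ref{lem:base}, define on $\mX_\star$
\[
U(z)=1+\|w\|^2+\|w\|_{H^4}^{1/(2a_0)}+\Lambda(\pi)^{1/(576a_0)}.
\]
Its sublevel sets are compact in $\mX$. The goal of this section is the following drift condition, which is proved in Section~\ref{sec:drift}.

\begin{proposition}\label{prop:drift}
There are $\gamma\in(0,1)$ and $q\ge1$, with $q=1$ under \textup{(N)}, such that the following holds. For each $z\in\mX_\star$ there is a random variable $y\ge0$, a measurable function of $z$ and $W|_{[0,1]}$, with $\PP(y>t)\le Ce^{-ct}$ and
\[
U(z_1)\le\gamma U(z)+y,\qquad\sup_{t\le1}U(z_t)\le C(U(z)+y),\qquad Y\le C(U(z)+y)^q.
\]
\end{proposition}

\subsection{A complex control problem}\label{sec:control}

Let $R$ be a large integer, and set
\[
n=R^{12},\qquad N=n^{12},\qquad T=R^{-3}.
\]
Let $\mG$ be the space of real paths on $[0,T]$ that start at zero, take values in the range of $P_{\sqrt2}$, and are linear between the points of the grid of mesh $N^{-4}$. In this subsection we fix a real solution $w$ with $\sup_{[0,T]}\|w\|_{H^1}\le3R$, and $\zeta_0$ with $\|\zeta_0\|=1$ and $\Lambda(\zeta_0)\le N^2$. Lemma~\ref{lem:holo} applies with $r=c/R$. For $g\in\mG_\CC$ with $|g|\le N^{-4}$, Lemma~\ref{lem:dir} applies to $\zeta^g$ with $b=CR$. In particular, $\Lambda(\zeta^g)$ grows by at most a factor $2$ on any subinterval of $[0,T]$.

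\begin{lemma}\label{lem:control}
There is $g\in\mG_\CC$ with $|g|\le N^{-5}$ and $\|\zeta^g_T\|\ge\exp(-CN^2/\sqrt n)$.
\end{lemma}

Dissipation lowers $\Lambda$ quickly unless the Fourier mass sits on a thin annulus. That case is handled by the next lemma.

\begin{lemma}\label{lem:kick}
Let $g\in\mG_\CC$ vanish after time $s$, with $|g|\le N^{-5}$. Suppose that $\Lambda(\zeta^g_s)=M^2$ with $N^{1/2}\le M\le2N$, that $\mD(\zeta^g_s)\le n^{1/4}M$, and that $s+t_\star\le T$ for $t_\star=\sqrt n/M$. Then there is $h\in\mG_\CC$, supported in $[s,s+t_\star]$, with $|h|\le N^{-7}$ and
\[
\Lambda(\zeta^{g+h}_{s+t_\star})\le M^2\exp(-\sqrt n\,t_\star/200).
\]
\end{lemma}

\begin{proof}
We measure time from $s$, and normalize $\zeta=\zeta^g_s$ to have norm one. Put
\[
A=\sqrt M,\qquad\tau=\frac n{AM},\qquad d=\frac n{40},\qquad\Gamma=AM-M^2.
\]
Since $M\ge n^6$, we have $nM\tau\le1/n$.

\emph{Step 1: the kick.} By Chebyshev's inequality, three quarters of the mass of $\zeta$ lie in the annulus $||j|-M|\le2n^{1/4}$. Cut it into $\sqrt n$ equal sectors. One of them, $\Sigma$, has mass at least $cn^{-1/2}$. Let $\theta$ be a unit vector pointing into $\Sigma$. The modes with $|l|^2\le2$ form two orthogonal frames at an angle $\pi/4$. So we can choose orthogonal $l_1,l_2$ among them such that $\hat l_i=l_i/|l_i|$ satisfies $\hat l_i\cdot\theta\le-\sin(\pi/8)$ for $i=1,2$.

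Let $\phi$ be linear between grid points, with values in $[0,1]$, supported in $[0,\tau]$, and equal to one there outside a set of measure $4N^{-4}$. For $a\in\CC^2$ define
\[
h_a=\phi(t)\sum_{i=1,2}a_i\alpha_ie_{l_i},\qquad\alpha_i=A\,|l_i|\,|\hat l_i\wedge\theta|.
\]
By \eqref{eq:c},
\[
\alpha_ic(l_i,j)=\kappa_i(j)\big(1-\vs|l_i|^2/|j|^2\big),\qquad\kappa_i(j)=A\,|\hat l_i\wedge\theta|\,(\hat l_i\wedge j).
\]
The factor in parentheses has modulus at most one. Moreover
\begin{equation}\label{eq:kappa}
\kappa_i(j+l_i)=\kappa_i(j),\qquad A\,\theta\cdot j\le|\kappa_1(j)|+|\kappa_2(j)|\le A|j|.
\end{equation}

\emph{Step 2: Taylor coefficients.} For $|a_i|\le2$ we have $\|h_a\|_*^2\le CA^2\tau\le Cn^{-2}$, so Lemma~\ref{lem:holo} applies to $g+h_a$. The vorticity is $h_a+\tilde w^a$, with $\tilde w^a$ holomorphic in $a$ and $\|\tilde w^a\|_{H^1}\le CR$. Expand $\zeta^{g+h_a}=\sum_ma_1^{m_1}a_2^{m_2}\zeta^{(m)}$ and let $Z=(\zeta^{(m)})_{0\le m_1,m_2\le n}$. Initially $\zeta^{(0)}=\zeta$ and the other components vanish. The vector $Z$ solves the closed system
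\begin{equation}\label{eq:Z}
\partial_tZ=\Delta Z-\phi\sum_i\alpha_i\mathsf S_iL_{l_i}Z-\mathcal LZ.
\end{equation}
Here $\mathsf S_i$ is the truncated shift that raises $m_i$ by one. The operator $\mathcal L$ is the compression, to these coefficients, of multiplication by $L_{\tilde w^a}$ on the Hardy space of the unit bidisc. By Parseval's identity and \eqref{eq:prod}, $\mathcal L$ has norm at most $CR$ from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$.

\emph{Step 3: there is $t_1\le2/M$ with $\Lambda(Z_{t_1})\le(M-d)^2$.} Suppose that there is none. By \eqref{eq:kappa} and the inequality of arithmetic and geometric means,
\[
\Big|\Big\langle\sum_i\alpha_i\mathsf S_iL_{l_i}Z,Z\Big\rangle\Big|\le\sum_{m,j}\big(|\kappa_1(j)|+|\kappa_2(j)|\big)|\hat\zeta^{(m)}(j)|^2\le A\Lambda^{1/2}\|Z\|^2.
\]
Therefore $\ddt\log\|Z\|\le-\Lambda+(A+CR)\Lambda^{1/2}$. The right side is decreasing in $\Lambda\ge(M-d)^2$, so it is at most $\Gamma+CnM$. Hence
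\begin{equation}\label{eq:Zup}
\|Z_t\|\le Ce^{\Gamma t},\qquad t\le\tau.
\end{equation}

Give the entry $\hat\zeta^{(m)}(j')$ the label $j=j'-m_1l_1-m_2l_2$, and let $\Pi$ project onto the entries with label in $\Sigma$. The first two terms on the right of \eqref{eq:Z} preserve labels. Let $\mathcal A$ be the operator that acts on the entries with label $j\in\Sigma$ as $-|j|^2-\kappa_1(j)\mathsf S_1-\kappa_2(j)\mathsf S_2$. By \eqref{eq:kappa}, $\|e^{t\mathcal A}\|\le Ce^{\Gamma t}$ for $t\le\tau$. We have $|j'-j|\le Cn$ and $\|\Pi\mathcal LZ\|\le CRM\|Z\|$, so
\[
\|\partial_t\Pi Z-\mathcal A\Pi Z\|\le C\big(nM+AM\mathbf 1_{\phi\ne1}\big)\|Z\|,\qquad t\le\tau.
\]
Duhamel's formula and \eqref{eq:Zup} now give
\begin{equation}\label{eq:duhamel}
\|\Pi Z_\tau-e^{\tau\mathcal A}\Pi Z_0\|\le Cn^{-1}e^{\Gamma\tau}.
\end{equation}

The entry of $e^{\tau\mathcal A}\Pi Z_0$ with index $m$ and label $j$ has modulus
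\[
e^{-\tau|j|^2}|\hat\zeta(j)|\,\frac{x_1^{m_1}x_2^{m_2}}{m_1!\,m_2!},\qquad x_i=\tau|\kappa_i(j)|.
\]
For $j\in\Sigma$ we have $x_i\in[n/10,9n/10]$ by the choice of $l_i$. Also $x_1+x_2\ge n-C$, by \eqref{eq:kappa} and because $\Sigma$ has angle $2\pi/\sqrt n$. Keep only the entries with $x_i-\sqrt n\le m_i\le x_i$. For these, $x_i^{m_i}/m_i!\ge ce^{x_i}/\sqrt n$ by Stirling's formula, and there are about $n$ of them for each $j$. Their total norm is thus at least $cn^{-3/4}e^{n-\tau M^2}=cn^{-3/4}e^{\Gamma\tau}$. They have $m_i\ge n/11$, and $l_i\cdot j\le-|j|/3$, so their frequencies satisfy $|j'|\le M-2d$. By \eqref{eq:Zup} and \eqref{eq:duhamel}, the ratio $\rho_t=\|P_{M-2d}Z_t\|/\|Z_t\|$ satisfies
\[
\rho_\tau\ge cn^{-3/4}.
\]

After time $\tau$ we have $\phi=0$, so
\[
\ddt\|P_{M-2d}Z\|\ge-(M-2d)^2\|P_{M-2d}Z\|-CRM\|Z\|,\qquad\ddt\log\|Z\|\le-(M-d)^2+CRM.
\]
Hence $\dot\rho\ge dM\rho-CRM$. Since $R/d=40n^{-11/12}\ll\rho_\tau$, we get $\rho_{\tau+1/M}\ge\rho_\tau e^{d/2}>1$. This is impossible, and Step 3 is proved.

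\emph{Step 4: return to a small control.} If $t_1<\tau$, redefine $\phi$ to be zero at all grid points after the first one in $[t_1,\infty)$. This does not change $Z$ on $[0,t_1]$. In either case, Lemma~\ref{lem:dir} applies to $Z$ on $[t_1,t_\star]$ with $\int b^2\le CR^2t_\star$. As $R^2Mt_\star=R^8\ll d$, we get $\Lambda(Z)\le M^2-dM$ on this interval. The component $\zeta^{(0)}$ is the solution without the kick, so Lemma~\ref{lem:dir} also gives $\|Z_{t_1}\|\ge\|\zeta^{(0)}_{t_1}\|\ge\exp(-M^2t_1-CR^2)$. Since $dMt_\star=n^{3/2}/40$, we conclude that
\[
\log\|Z_{t_\star}\|\ge-M^2t_\star+dMt_\star/2.
\]
By Parseval's identity on the torus $|a_1|=|a_2|=N^{-10}$, some $a$ on that torus has $\|\zeta^{g+h_a}_{t_\star}\|\ge N^{-20n}\|Z_{t_\star}\|$. Take $h=h_a$, so that $|h|\le CN^{-10}AN^2\le N^{-7}$. Because $n\log N\ll n^{3/2}$, Lemma~\ref{lem:dir} gives
\[
\int_0^{t_\star}\Lambda(\zeta^{g+h}_t)\ud t\le M^2t_\star-dMt_\star/4.
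\]
So $\Lambda\le M^2-dM/4$ at some time, and then $\Lambda\le M^2-dM/5$ at time $t_\star$. Finally, $d/M=\sqrt n\,t_\star/40$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:control}]
We build $g$ forward in time, starting from $g=0$. While $\mD>n^{1/4}\Lambda^{1/2}$ we do nothing, and Lemma~\ref{lem:dir} gives $\dot\Lambda\le-\sqrt n\Lambda/2$. At the first time when this fails, we add the control of Lemma~\ref{lem:kick}, and we resume after its interval. We stop once $\Lambda\le N$, or when the next interval would not fit in $[0,T]$. There are at most $CN$ kicks, so $|g|\le N^{-5}$. By construction $\Lambda(\zeta^g_t)\le CN^2e^{-c\sqrt n\,t}+2N$ on $[0,T]$. Integrate this and use Lemma~\ref{lem:dir}.
\end{proof}

\subsection{From one control to typical noise}

\begin{lemma}\label{lem:hf}
Let $R$ be a large integer and $\Lambda(\pi_0)\le R^{288}$. Outside an event of probability $Ce^{-cR}$, the bound $\sup_{[0,1]}\|w\|_{H^1}\le R$ implies
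\[
\sup_{t\le1}\Lambda(\pi_t)\le2R^{288},\qquad\Lambda(\pi_1)\le R^{287}.
\]
\end{lemma}
\begin{proof}
We keep the notation of Section~\ref{sec:control}, so $R^{288}=N^2$. While $\|w\|_{H^1}\le R$, the quotient $\Lambda$ at most doubles in time $T$. We use the Markov property at the $R^3$ multiples of $T$. It then suffices to show that if $\|w_0\|_{H^1}\le R$ and $\Lambda(\pi_0)\le N^2$, then
\begin{equation}\label{eq:onestep}
\PP\Big(\sup_{[0,T]}\|w\|_{H^1}\le R,\ \Lambda(\pi_T)>N^2/R\Big)\le Ce^{-cR}.
\end{equation}
Let $\xi\in\mG$ be the linear interpolation of $P_{\sqrt2}W$. It is a standard Gaussian vector in $(\mG,|\cdot|)$, independent of $W^\perp=W-\xi$. Put $[g]=200\|g\|_*/r$ with $r=c/R$. Outside an event of probability $Ce^{-cR}$, we have $\sup_{[0,T]}\|W^\perp\|_{H^2}\le1$ and $[\xi]\le1$.

Condition on such a $W^\perp$, and let $\bar w$ be the solution it drives. By \eqref{eq:prod}, $v=\bar w-W^\perp$ satisfies $\ddt\|v\|_{H^1}^2\le C(1+\|v\|_{H^1}^4)$. Hence $\|\bar w\|_{H^1}\le3R$ on $[0,T]$. By Lemmas~\ref{lem:holo} and~\ref{lem:control}, Lemma~\ref{lem:remez} applies to $F(g)=\zeta^g_T/C$, with $\varrho=200$, $K=CN^4$ and $L=CN^2R^{-6}$. Taking $y=RL$, we find that $\|\zeta_T\|\ge\exp(-CN^2R^{-5})$ outside an event of probability $CN^2e^{-cR}$.

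If also $\|w\|_{H^1}\le R$ on $[0,T]$, then Lemma~\ref{lem:dir} gives $\int_0^T\Lambda\le CN^2R^{-5}$. So $\Lambda(\pi_T)\le2\min_{[0,T]}\Lambda\le CN^2R^{-2}$, which proves \eqref{eq:onestep}.
\end{proof}

\subsection{Exponential tails for non-degenerate noise}

Under (N), a single interaction reaches the lowest modes. This lets us use Lemma~\ref{lem:remez} with $L$ comparable to $\log\varrho$.

\begin{lemma}\label{lem:nd}
Assume \textup{(N)} and fix $A\ge1$. There are $\ve,c,C>0$ such that the following holds for all large $x$. Let $\|w_0\|_{H^4}+\Lambda(\pi_0)\le x^A$ and $\zeta_0=\pi_0$. Let $\tau$ be the first time at which $\int_0^\tau\|w\|_{H^1}^2=\ve\log x$ or $\tau=x^{-3/4}$. Then
\[
\PP\big(\|\zeta_\tau\|\le x^{-C}e^{-y}\big)\le Ce^{-cy},\qquad0<y\le x.
\]
\end{lemma}
\begin{proof}
We will fix a large integer $b$, and then a large integer $b'$. Constants denoted $C_1$ depend on neither. Let $t_0=x^{-b}$, and let $\mG$ be the space of real paths that start at zero, take values in the range of $P_{x^{b'}}$, are linear on a uniform grid of $[0,t_0]$ with $\lceil x^{b'}\rceil$ cells, and are constant after $t_0$. Split $W=W^\perp+\xi$ as before, with $\xi$ standard Gaussian in $\mG$. Outside an event of probability $Ce^{-cx^2}$,
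\[
\sup_{[0,1]}\|W^\perp\|_{H^5}\le2x,\qquad\sup_{[0,1]}\|\xi\|_{H^2}\le x\sqrt{t_0}.
\]
Condition on such a $W^\perp$, and let $(\bar w,\bar\zeta)$ be the solution it drives, with propagator $\bar S_{t,t'}$. Let $T$ be the first time at which $\int_0^T\|\bar w\|_{H^1}^2=4\ve\log x$ or $T=x^{-3/4}$. By \eqref{eq:prod}, Lemma~\ref{lem:dir} and Gr\"onwall's lemma, $\|\bar w\|_{H^4}+\|\bar\zeta\|_{H^1}\le x^{C_1}$ on $[0,T]$. Consequently $T\ge x^{-C_1}$, the radius in Lemma~\ref{lem:holo} satisfies $r\ge x^{-C_1}$, and $\|\bar\zeta_t-\pi_0\|\le x^{C_1}\sqrt t$.

\emph{Step 1: one interaction.} Let $j$ maximize $|\hat\pi_0(j)|/|j|^\vs$, and call the maximum $m_0$. Since $\Lambda(\pi_0)\le x^A$, we have $m_0\ge x^{-C_1}$ and $|j|\le x^{C_1}$. Choose $l$ with $|l|^2\le2$ at an angle between $5\pi/8$ and $7\pi/8$ from $j$. Put $k=l-j$ and $f=L_k\pi_0$. Then $|k\wedge j|\ge c|j|$ and $|k|^2-|j|^2\ge c|j|$, so \eqref{eq:c} gives
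\[
|\hat f(l)|\ge cm_0/|k|\ge x^{-C_1},\qquad|\hat f(l')|\le2|l'|^{1+\vs}m_0/|k|\quad\text{for all }l'.
\]
Let $s=2+\vs$. We sum the second bound over $|l'|\le x^{C_1}$, and use $\|f\|_{H^{-1}}\le C|k|$ for the remaining modes. This gives
\[
\|f\|_{H^{-s}}\le C\sqrt{\log x}\,|\hat f(l)|.
\]
By \eqref{eq:prod}, $\bar S_{t,t'}$ has norm at most $x^{1/8}$ on $H^{-s}$ if $\ve$ is small. By \eqref{eq:c}, $|\langle L_w\psi,e_l\rangle|\le C\|w\|_{H^1}\|\psi\|_{H^{-s}}$ for all $w,\psi$. Also $\int_0^T\|\bar w\|_{H^1}\le Cx^{-3/8}\sqrt{\log x}$. The equation for the mode $l$ therefore gives $|\langle\bar S_{t,T}f,e_l\rangle-\hat f(l)|\le|\hat f(l)|/4$ for all $t\le T$. For $b$ large we have $t_0\le T$, and $\bar\zeta_t$ is so close to $\pi_0$ that
\begin{equation}\label{eq:inject}
|\langle\bar S_{t,T}L_k\bar\zeta_t,e_l\rangle-\hat f(l)|\le|\hat f(l)|/2,\qquad t\le t_0.
\end{equation}
We also take $b$ so large that $x^2\sqrt{t_0}\le r$.

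\emph{Step 2: a direction with large derivative.} Let $F(g)=\zeta^g_T$. Let $\phi$ be the tent function of height one on $[0,t_0]$, and set
\[
h_t=\phi(t)e_k+\int_0^t\phi(t')\big(\nu|k|^2e_k+B(\bar w_{t'},e_k)+B(e_k,\bar w_{t'})\big)\ud t'.
\]
The derivative of the vorticity in the direction $h$ is exactly $\phi e_k$. So
\[
DF(0)h=-\int_0^{t_0}\phi(t)\bar S_{t,T}L_k\bar\zeta_t\ud t,
\]
and this has norm at least $t_0|\hat f(l)|/4$ by \eqref{eq:inject}. The path $h$ is constant after $t_0$, and $\|\dot h\|_{H^3}\le x^{C_1}/t_0$. Cauchy's estimate gives $\|DF(0)g\|\le x^{C_1}\|g\|_*$. For $b'$ large, the interpolation $g\in\mG_\CC$ of $P_{x^{b'}}h$ therefore satisfies $\|DF(0)g\|\ge x^{-C}$.

\emph{Step 3: conclusion.} Put $[g]=x\|g\|_*/r$, so that $[\xi]\le1$ on our event. By (N), $|\cdot|\le x^C[\cdot]$ on $\mG_\CC$. By Cauchy's estimate, some complex multiple $g_0$ of $g$ has $|g_0|,[g_0]\le1$ and $\|F(g_0)\|\ge x^{-C}$. Apply Lemma~\ref{lem:remez} to $x^{-C}F$, with $\varrho=x$, $K=x^C$ and $L=C\log x$. After enlarging $C$, it gives
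\[
\PP\big([\xi]\le1,\ \|\zeta_T\|\le x^{-C}e^{-y}\bigm|W^\perp\big)\le e^{-cy}.
\]
If $[\xi]\le1$, then $\|w-\bar w\|_{L^2([0,T];H^1)}\le2$. Hence $\tau\le T$ and $\|\zeta_T\|\le x^C\|\zeta_\tau\|$, and the lemma follows.
\end{proof}

\subsection{Proof of the drift condition}\label{sec:drift}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Let $x=U(z)+t$ with $t$ large. We use \eqref{eq:energy}, Lemma~\ref{lem:base}, and Lemma~\ref{lem:hf} with $R=\lceil Cx^{2a_0}\rceil$. With probability at least $1-Ce^{-ct}$, they give
\begin{equation}\label{eq:good}
\sup_{s\le1}U(z_s)+\int_0^1\|w\|_{H^1}^2\le Cx,\qquad U(z_1)\le e^{-\nu}\|w_0\|^2+t+Cx^{287/288}.
\end{equation}
The second bound implies $U(z_1)\le\gamma U(z)+Ct$ for any fixed $\gamma\in(e^{-\nu},1)$. The first implies $Y\le Cx^q$ with $q=576a_0$. Defining $y$ as the least nonnegative number for which the three inequalities hold, we obtain the proposition for this $q$.

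Now assume (N). We must show that $Y\le Cx$ with probability at least $1-Ce^{-ct}$. On the event \eqref{eq:good}, the hypothesis of Lemma~\ref{lem:nd} holds at all times in $[0,1]$, for a fixed $A$. Iterate the stopping time of that lemma to obtain $0=\tau_0<\tau_1<\cdots$. On \eqref{eq:good} we have $\tau_I\ge1$ for $I=\lceil Cx/\log x\rceil$. If $z_{\tau_i}$ satisfies the hypothesis of the lemma, put
\[
y_i=x\wedge\big(\log\|\zeta_{\tau_i}\|-\log\|\zeta_{\tau_{i+1}}\|-C\log x\big)_+,
\]
and otherwise put $y_i=0$. By the strong Markov property, $e^{cy_i}$ has conditional expectation at most $C$ given the past at $\tau_i$. So $\PP(\sum_{i<I}y_i\ge x)\le C^Ie^{-cx}\le Ce^{-cx/2}$.

Suppose that \eqref{eq:good} holds and that $\sum_{i<I}y_i<x$. Between time $1$ and the next $\tau_i$, the norm of $\zeta$ grows by at most a factor $x^C$. Hence $\|\zeta_1\|\ge e^{-Cx}$. By Lemma~\ref{lem:dir}, $\int_0^1\Lambda\le Cx$, and so $Y\le Cx$.
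\end{proof}

\section{Non-degeneracy of the Malliavin matrix}

We work with the unnormalized pair $(w,\zeta)$. The result of this section says that its Malliavin matrix is injective.

\begin{proposition}\label{prop:dense}
For every $z\in\mX$, almost surely, the derivative of $(w_1,\zeta_1)$ in the Cameron--Martin directions has dense range in $\mH\times\mH$.
\end{proposition}

Let $F(w,\zeta)=(\nu\Delta w-B(w,w),\Delta\zeta-L_w\zeta)$ be the drift, and let $E_k=(e_k,0)$. Suppose that $\eta_1$ is orthogonal to the range; it may depend on the noise. Let $\eta_t=(p_t,\psi_t)$ solve the backward equation $\partial_t\eta=-DF(w_t,\zeta_t)^*\eta$. Then $\int_0^1\langle p_t,\dot h_t\rangle\ud t=0$ for every Cameron--Martin path $h$.

For a polynomial vector field $X$, set $f_X(t)=\langle\eta_t,X(w_t,\zeta_t)\rangle$, extended linearly to complex $X$. Let $\mV$ be the space of $X$ with $f_X=0$ on $(0,1)$. Thus $E_l\in\mV$ whenever $\sigma_l>0$. We use the bracket $[X,X']=DX'\,X-DX\,X'$. On $(0,1)$, the functions $w,\zeta,\eta$ are continuous in $H^8$, and $w-W,\zeta,\eta$ are $C^1$ in $H^6$. Under (D), the same holds in every $H^r$.

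\subsection{Extraction of brackets}

The following lemma uses the ``true roughness'' of Brownian motion \cite{FS}; compare \cite{MP}.

\begin{lemma}\label{lem:bracket}
Let $r=6$ under \textup{(N)}, and let $r$ be any integer under \textup{(D)}. Outside a null set that does not depend on $\eta_1$, the following holds. If $X\in\mV$ is continuous from $H^r\times H^r$ to $\mH\times\mH$, then $[F,X]\in\mV$, and $[E_l,X]\in\mV$ whenever $\sigma_l>0$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the closed span of the forced modes in $H^r$. For fixed $s$, the variables $2^{n/2}(W_{s+2^{1-n}}-W_{s+2^{-n}})$ are independent, with a common law whose support is $\mathcal N$. So almost surely, for all rational $s$, every tail of this sequence is dense in $\mathcal N$. On this event, a continuous functional $\ell$ with $\ell(W_t-W_s)=O((t-s)^{2/3})$ as $t\downarrow s$ must vanish on $\mathcal N$.

Put $\Phi(t,\omega)=\langle\eta_t,X(w_t-W_t+\omega,\zeta_t)\rangle$. This is $C^1$ in $t$ and polynomial in $\omega$, and $\Phi(t,W_t)=0$. Since $W$ is $\frac13$-H\"older, Taylor's formula gives $D_\omega\Phi(s,W_s)(W_t-W_s)=O((t-s)^{2/3})$. Hence $D_\omega\Phi(s,W_s)$ vanishes on $\mathcal N$ for rational $s$, and then for all $s$ by continuity. This says that $[E_l,X]\in\mV$.

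Iterating, all derivatives of $\Phi(t,\cdot)$ along $\mathcal N$ vanish at $W_t\in\mathcal N$. So $\Phi=0$ on $(0,1)\times\mathcal N$. Therefore $f_{[F,X]}(t)=(\partial_t\Phi)(t,W_t)=0$.
\end{proof}

\begin{lemma}\label{lem:orth}
On $(0,1)$ we have $p=0$, and for all $k,l\in\ZZ^2_*$,
\[
\langle\psi,[L_l,L_k]\zeta\rangle=\langle\psi,[L_l,[\Delta,L_k]]\zeta\rangle=0.
\]
\end{lemma}
\begin{proof}
Under (N), every mode is forced, so $E_k\in\mV$ for all $k$. Under (D), we work with polynomial fields that are continuous on smooth functions. By the Jacobi identity, those $X'$ with $[X',\mV]\subset\mV$ form a Lie algebra. It contains $F$ and the forced $E_l$, by Lemma~\ref{lem:bracket}. We have
\[
[E_l,[F,E_k]]=(k\wedge l)\big(|k|^{-2}-|l|^{-2}\big)E_{k+l}.
\]
The modes $|l|^2\le2$ generate $\ZZ^2$ and have two different lengths, so this rule produces every mode \cite[Corollary~4.5]{HM06}. Thus every $E_k$ lies in $\mV$ and in the Lie algebra. In both cases $p=0$, and we may bracket with every $E_l$.

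For an operator $A$, let $X_A=(0,A\zeta)$. The second component of $[F,E_k]$ is $L_k\zeta$, so $X_{L_k}\in\mV$. Next,
\[
[F,X_A]=(0,[A,\Delta-L_w]\zeta),\qquad[E_l,[F,X_A]]=X_{[L_l,A]}.
\]
Let $A=L_k$ or $A=[\Delta,L_k]$. Then $X_A$ and $[F,X_A]$ are continuous on $H^6\times H^6$. So $X_A\in\mV$ implies $X_{[L_l,A]}\in\mV$ for all $l$. Expanding $L_w=\sum\hat w(l)L_l$, it also implies $X_{[\Delta,A]}\in\mV$. Apply this first to $L_k$ and then to $[\Delta,L_k]$.
\end{proof}

\subsection{The high-frequency limit}

We use two unique continuation theorems. Both are local, so they apply on $\TT^2$ by lifting. Let $I$ be an open interval, let $O\subset\TT^2$ be open and nonempty, and let $u\in C(I;C^1)$ be a divergence-free vector field.
\begin{itemize}
\item[(a)] If $\vartheta\in C(I;H^2(\TT^2))$, not necessarily of mean zero, solves $\partial_t\vartheta+u\cdot\nabla\vartheta=\Delta\vartheta$ and vanishes on $I\times O$, then it vanishes on $I\times\TT^2$ \cite{SS}.
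\item[(b)] The same holds for divergence-free solutions $v\in C(I;H^2)$ of $\partial_tv+u\cdot\nabla v+v\cdot\nabla u+\nabla\mathsf p=\Delta v$ \cite{FL,Fabre}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
It suffices to show that $\psi_t=0$ for all $t\in(0,1)$, since then $\eta_1=0$ by continuity. Fix $\theta\in\ZZ^2_*$ and $m\in\ZZ^2$. In Lemma~\ref{lem:orth} take $k=n\theta$ and $l=m-k$, and let $n\to\infty$. Both brackets map $e_j$ to a multiple of $e_{j'}$, where $j'=j+m$.

\emph{PSA.} The multiplier of $[L_l,[\Delta,L_k]]$ is
\[
\frac{(l\wedge j')(k\wedge j)\big(|j|^2-|j+k|^2\big)-(k\wedge j')(l\wedge j)\big(|j+l|^2-|j'|^2\big)}{|k|^2|l|^2}\ \longrightarrow\ \frac{2(\theta\wedge j)(\theta\wedge j')}{|\theta|^2}.
\]
It is $O(|j|^3)$, uniformly in large $n$. By dominated convergence, the Fourier coefficient at $-m$ of $\partial_{\theta^\perp}\zeta\,\partial_{\theta^\perp}\psi$ vanishes. Hence this product is zero for all $\theta$. So at each point $\nabla\zeta=0$ or $\nabla\psi=0$.

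If $\psi_t\ne0$ for some $t$, then $\nabla\psi\ne0$ on some set $I\times O$, with $O$ a ball. There $\nabla\zeta=0$, and the equation shows that $\zeta$ equals a constant. Apply (a) to $\zeta$ minus this constant. Since $\zeta$ has mean zero, it vanishes for $t\in I$. This contradicts Lemma~\ref{lem:dir}.

\emph{LNS.} The multiplier of $L_kL_l$ is $c(k,j+l)c(l,j)$. By \eqref{eq:c} it is $O(|j|^2/n)$. As $n\to\infty$,
\[
n^2c(k,j+l)\to-\frac{2(\theta\wedge j')(\theta\cdot j')}{|\theta|^4},\qquad\frac{c(l,j)}n\to\frac{\theta\wedge j}{|j|^2}.
\]
For $L_lL_k$ the same holds with $-\theta$ in place of $\theta$, which changes the sign of the product. So the multiplier of $n[L_l,L_k]$ tends to
\[
\frac{4(\theta\wedge j')(\theta\cdot j')(\theta\wedge j)}{|\theta|^4|j|^2}.
\]
As before, $(\partial_{\theta^\perp}\Delta^{-1}\zeta)\,\partial_\theta\partial_{\theta^\perp}\psi=0$ for all $\theta$. So at each point either $K*\zeta=0$, or the trace-free part of $\nabla^2\psi$ vanishes.

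If $\psi_t\ne0$ for some $t$, that trace-free part is not identically zero. Then $v=K*\zeta$ vanishes on some set $I\times O$. It solves the equation in (b) with $u=K*w$, so $\zeta=0$ for $t\in I$. This is again a contradiction.
\end{proof}

\section{Weak irreducibility}

Let $\pi_\star=\sqrt2\cos x_1$, $z_\star=(0,\pi_\star)$ and $u_\star=U(z_\star)+1$.

\begin{proposition}\label{prop:irr}
For all $u,\rho>0$ there are $m\in\mathbf N$ and $p>0$ such that
\[
\PP_z\big(\|z_m-z_\star\|<\rho,\ U(z_m)<u_\star\big)\ge p\qquad\text{whenever }U(z)\le u.
\]
\end{proposition}

Call $\phi=\alpha e_l+\bar\alpha e_{-l}$, with $|l|^2\le2$ and $\alpha\in\CC$, a \emph{shear}. Let $\mathfrak S$ be the semigroup generated by the operators $e^{t(\Delta-L_\phi)}$, with $t\ge0$ and $\phi$ a shear.

\begin{lemma}\label{lem:steer}
For every $\pi\in\Sph$, the closure $\mR$ of $\{cS\pi:c\ge0,\ S\in\mathfrak S\}$ contains $\pi_\star$.
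\end{lemma}
\begin{proof}
The cone $\mR$ is invariant under $\mathfrak S$, and under $P_1=\lim_{t\to\infty}e^te^{t\Delta}$. We first show that $P_1\mR\ne\{0\}$. The closed complex span $\mathcal W$ of $\mR$ is invariant under $e^{t\Delta}$, and so under the eigenprojections of $\Delta$. If $f\in\mathcal W$ is an eigenfunction, differentiating at $t=0$ shows that $L_lf\in\mathcal W$ for $|l|^2\le2$. Since $L_l$ is a weighted shift, it is enough to find, for each $j$ with $|j|>1$, such an $l$ with $c(l,j)\ne0$ and $|j+l|<|j|$. By symmetry we may assume $j_1\ge j_2\ge0$. Then $l=(-1,0)$ works if $j_2\ge1$, and $l=(-1,1)$ works if $j_2=0$.

For $f$ in the range of $P_1$, we have $e^sP_1e^{s(\Delta-L_\phi)}f=f-sP_1L_\phi f+O(s^2)$. Composing these maps, we see that $P_1\mR$ is invariant under $\exp(-P_1L_\phi P_1)$. Take $l=(1,-1)$, and use the coordinates $(a,b)=(\hat f(1,0),\hat f(0,1))$. By \eqref{eq:c}, $P_1L_\phi P_1$ acts as $(a,b)\mapsto(\frac12-\vs)(\alpha b,-\bar\alpha a)$. As in \cite{PR}, the exponentials of these maps generate $SU(2)$, which is transitive on spheres in $\CC^2$.
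\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irr}]
The target set is open in $H^4\times H^1$, so its probability is lower semicontinuous in $z\in\mX$. The set $\{U\le u\}$ is compact. It therefore suffices to find $m$ such that each $z$ in this set is steered to the target at time $m$ by some path with values in the range of $P_{\sqrt2}$. All such paths lie in the support of $W$. The unforced time-one map fixes $z_\star$ and is continuous from $\mX$ to $H^4\times H^1$. So it is enough to reach a given ball $\{\|z-z_\star\|<4\ve\}$ at a common time.

Without forcing, $w_t\to0$ uniformly over $\{U\le u\}$, and $\int_0^\infty\|w\|_{H^1}^2\le u/(2\nu)$. By Lemma~\ref{lem:dir}, $\pi_t$ stays in a compact set $\mathcal K\subset\Sph$.

Shears satisfy $B(\phi,\phi)=0$. Hence a smooth vorticity path that starts from zero and is a shear at each time is produced by an admissible control. Such paths, also ending at zero, approximate in $L^2_tH^1$ any piecewise constant path of shears. By Lemma~\ref{lem:steer}, each $(0,\pi)$ can thus be steered to some $(0,\pi')$ with $\|\pi'-\pi_\star\|<\ve$. The same control works for nearby $\pi$, so finitely many controls cover $\mathcal K$. Extend them by zero forcing to a common integer time. The heat flow keeps $\pi'$ within $2\ve$ of $\pi_\star$.

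By continuity, every point of some neighbourhood of $\{0\}\times\mathcal K$ is steered into the ball by one of these controls. The unforced flow brings all of $\{U\le u\}$ into this neighbourhood at a common time.
\end{proof}

\section{Proof of the main theorem via asymptotic coupling}

Iterating Proposition~\ref{prop:drift} along a trajectory gives variables $y_k$ and $Y_k$, attached to the step from time $k$ to time $k+1$. The tail bound on $y_k$ holds conditionally on the past, and
\begin{equation}\label{eq:iter}
U(z_n)\le\gamma^nU(z_0)+\sum_{k<n}\gamma^{n-1-k}y_k.
\end{equation}
In particular, $\sup_t\EE U(z_t)^r\le C_rU(z_0)^r$ for every $r\ge1$.

\subsection{Construction of the coupling}

\begin{lemma}\label{lem:couple}
Let $u\ge1$ and $\ve\in(0,\frac12]$. There are $\rho_0,C>0$ such that the following holds whenever $U(z)\le u$ and $\rho=\|z-z'\|\le\rho_0$. There is an event $\mS$, determined by $z$ and the noise driving it, with $\PP(\mS)\ge1-\ve$. There are also a coupling of $z_1$ and $z_1'$ and an event $\mF$ with $\PP(\mF)\le C\rho$, such that
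\[
\dist(z_1,z_1')\le\rho\big(\ve\mathbf 1_\mS+e^Y\mathbf 1_{\mS^c}\big)\qquad\text{outside }\mF.
\]
\end{lemma}
\begin{proof}
By compactness, it suffices to treat $z$ near a fixed point $\bar z$. Let $\Psi(z,\omega)=(w_1,\pi_1)$, viewed as a function on an open subset of $\mH^2\times E$. The derivative of $(w_1,\zeta_1)$ in the initial data is compact. By Proposition~\ref{prop:dense}, for almost every $\bar\omega$ there is therefore a bounded operator $\mathsf R$ of finite rank, from $\mH^2$ to the Cameron--Martin space, with
\[
\|D_z\Psi+D_\omega\Psi\,\mathsf R\|<\ve
\]
at $(\bar z,\bar\omega)$. By continuity, the bound holds on a product of balls around this point. Choose a smaller ball around $\bar\omega$, whose radius is a point of differentiability of the monotone function $s\mapsto\PP(\|W-\bar\omega\|_E<s)$. Finitely many such balls carry mass at least $1-\ve$. Make them disjoint, and call the resulting sets $\mS_i$ and their operators $\mathsf R_i$. By the choice of the radii, $W$ lies within distance $s$ of the boundary of some $\mS_i$ with probability at most $Cs$.

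Let $\mS=\{W\in\bigcup\mS_i\}$ and $h_i=\mathsf R_i(z'-z)$. Put $W''=W+h_i$ if $W\in\mS_i$, and $W''=W$ otherwise. If $z'$ is driven by $W''$, the stated bound holds. On $\mS$ this is the mean value theorem, and on $\mS^c$ it is Lemma~\ref{lem:lip}. For any Borel set $\mathcal B$, the Cameron--Martin formula and the boundary estimate give
\[
\PP(W\in\mS_i,\ W+h_i\in\mathcal B)\le\PP\big(W\in(\mS_i+h_i)\cap\mathcal B\big)+C\rho\le\PP(W\in\mS_i\cap\mathcal B)+C\rho.
\]
So the law of $W''$ is within $C\rho$ of that of $W$ in total variation. By maximal coupling there is a copy $W'$ of $W$ with $\PP(W'\ne W'')\le C\rho$, and it can be chosen measurably in $(z,z')$ \cite[\S1.2]{KS}. Drive $z'$ by $W'$, and let $\mF=\{W'\ne W''\}$.
\end{proof}

\subsection{Asymptotic synchronization}

\begin{lemma}\label{lem:sync}
For all small $\rho$, any $z,z'\in\{U\le u_\star\}$ with $\|z-z'\|\le\rho$ admit a step-by-step coupling and a stopping time $\sigma\ge1$ such that
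\[
\|z_n-z_n'\|\le e^{-n}\quad\text{for }n<\sigma,\qquad\PP(\sigma=n)\le p_n(\rho).
\]
Here $p_n(\rho)\le Ce^{-cn^{1/q}}$ uniformly in $\rho$, and $p_n(\rho)\to0$ as $\rho\to0$ for each $n$.
\end{lemma}
\begin{proof}
The variables $y_k,Y_k$ refer to the first copy. We use a standard truncation argument. Let $\lambda=c'n^{1/q-1}$ with $c'$ small. If $y_k^q\le n$, then $\lambda y_k^q\le c'y_k$. So the conditional expectation of $e^{\lambda y_k^q}\mathbf 1_{y_k^q\le n}$ is at most $1+C\lambda$, and
\[
\PP\Big(\sum_{k<n}y_k^q>(C+1)n\Big)\le Cne^{-cn^{1/q}}+e^{-\lambda n}\le Ce^{-cn^{1/q}}.
\]
Combine this with \eqref{eq:iter}, Young's inequality in $\ell^q$ and Proposition~\ref{prop:drift}. We obtain $C_1$ such that
\begin{equation}\label{eq:ld}
\sum_{k<n}\big(U(z_k)+Y_k\big)\le C_1n\qquad\text{with probability at least }1-Ce^{-cn^{1/q}}.
\end{equation}

Fix $u=2C_1$ and $\ve=e^{-8(C_1+1)}$ in Lemma~\ref{lem:couple}, and let $\sqrt\rho\le\rho_0\wedge1$. At a time $k<\sigma$, use the coupling of that lemma if $U(z_k)\le u$. Otherwise use the same noise for both copies. Let $\sigma$ be the first $n$ such that $\mF$ occurs in the step ending at $n$, or $\|z_n-z_n'\|>\sqrt\rho\,e^{-n}$. The probability that $\sigma=n$ for the first reason is at most $C\sqrt\rho\,e^{-n}$.

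Let $\mathsf N_n$ count the times $k<n$ at which $U(z_k)\le u$ and $\mS$ occurs. If $\sigma=n$ for the second reason only, then
\begin{equation}\label{eq:sep}
\sqrt\rho\,e^{-n}<\dist(z_n,z_n')\le\rho\,\ve^{\mathsf N_n}\exp\Big(\sum_{k<n}Y_k\Big).
\end{equation}
For fixed $n$, the probability of this tends to zero with $\rho$, uniformly in $z,z'$. On the event \eqref{eq:ld}, at least half of the times $k<n$ have $U(z_k)\le u$. By Azuma's inequality we then have $\mathsf N_n\ge n/8$, outside an event of probability $e^{-cn}$. In that case the right side of \eqref{eq:sep} is at most $\rho e^{-n}$, so \eqref{eq:sep} fails.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the spectral gap]
Let $\|f\|_\infty+\operatorname{Lip}f\le1$. Write $\mU=U(z)+U(z')$ and $\mU_n=U(z_n)+U(z_n')$. By \eqref{eq:iter}, $\EE\mU_n\le\gamma^n\mU+C_0$ under any coupling. For $\beta\in(0,1]$, to be chosen, let
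\[
a_n=\sup_{z,z'\in\mX_\star}\frac{|P^nf(z)-P^nf(z')|}{1+\beta\mU}\le2.
\]
For $z,z'$ as in Lemma~\ref{lem:sync}, the Markov property at $\sigma$ and Cauchy--Schwarz give
\begin{equation}\label{eq:local}
|P^nf(z)-P^nf(z')|\le e^{-n}+\sum_{k=1}^n\ve_ka_{n-k},\qquad\ve_k=Cp_k(\rho)^{1/2}.
\end{equation}
By dominated convergence we can fix $\rho$ with $\sum\ve_k\le\frac14$.

Let $u_0=2C_0/(1-\gamma)$. By Proposition~\ref{prop:irr}, there are $m\ge1$ and $p>0$ with the following property. If $\mU\le u_0$, two independent copies satisfy the hypotheses of Lemma~\ref{lem:sync} at time $m$ with some probability $p'\ge p$. Choose $\beta=p/(4(u_0+C_0))$. For $\mU\le u_0$ and $n\ge m$, \eqref{eq:local} then gives
\[
|P^nf(z)-P^nf(z')|\le(1-p'+p/4)\,a_{n-m}+p'\sum_{k=1}^{n-m}\ve_ka_{n-m-k}+e^{m-n}.
\]
For $\mU>u_0$ we have instead, with a constant $\gamma'<1$,
\[
|P^nf(z)-P^nf(z')|\le a_{n-m}\big(1+\beta\tfrac{1+\gamma}2\mU\big)\le\gamma'a_{n-m}(1+\beta\mU).
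\]

The weight $\varphi(n)=\exp(\theta n^{1/q})$ is submultiplicative. For small $\theta>0$ we have $\sum\ve_k\varphi(k)\le\frac12$ and $\gamma''=\varphi(m)\max(\gamma',1-p/4)<1$. The two bounds above then give
\[
\varphi(n)a_n\le\gamma''\max_{k<n}\varphi(k)a_k+C.
\]
Hence $\varphi(n)a_n$ is bounded, which means that
\begin{equation}\label{eq:osc}
|P^nf(z)-P^nf(z')|\le C\big(U(z)+U(z')\big)e^{-\theta n^{1/q}}.
\end{equation}

The process is Feller, and \eqref{eq:iter} makes it tight. So there is a stationary measure $\mu$, under which $U$ has all moments. Every stationary measure is carried by $\mX_\star$, so \eqref{eq:osc} gives uniqueness. Integrate \eqref{eq:osc} in $z'$, and use $\EE U(z_s)\le CU(z)$ for $s\le1$. This gives
\begin{equation}\label{eq:mixU}
|P^tf(z)-\mu(f)|\le CU(z)e^{-ct^{1/q}}.
\end{equation}
The left side is at most $2$, so we may replace the right side by a multiple of its square root. This is \eqref{eq:mixing} with $\delta=1/q$.
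\end{proof}

\subsection{The spectral gap}

\begin{proposition}\label{prop:gap}
Assume \textup{(N)}. There are $\alpha,\eta>0$ such that, with $V=e^{\eta U}$, the seminorm
\[
[f]_\alpha=\sup_{z\ne z'\in\mX_\star}\frac{|f(z)-f(z')|}{\dist(z,z')^\alpha\,(V(z)+V(z'))}
\]
satisfies $[P^nf]_\alpha\le Ce^{-cn}[f]_\alpha$ for all $n$.
\end{proposition}
\begin{proof}
Let $[f]_0$ denote the same seminorm with $\alpha=0$. For small $\eta$, \eqref{eq:iter} gives $\EE V(z_n)^r\le CV(z)^{r\gamma^n}$ for $r\le4$. Since $q=1$, we also have $\EE e^{4\alpha Y}\le Ce^{C\alpha U(z)}$ for small $\alpha$. We claim that
\begin{equation}\label{eq:df}
[P^1f]_\alpha\le\tfrac12[f]_\alpha+C[f]_0.
\end{equation}
Let $U(z)\ge U(z')$. Using the same noise for both copies, Lemma~\ref{lem:lip} gives
\[
\EE\,\dist(z_1,z_1')^\alpha\big(V(z_1)+V(z_1')\big)\le C\dist(z,z')^\alpha e^{(C\alpha+\gamma\eta)U(z)}.
\]
Fix $\alpha\le\frac12$ with $C\alpha<(1-\gamma)\eta$. This settles the case $U(z)>u$, for a large $u$. If $U(z)\le u$ and $\rho=\|z-z'\|\le\rho_0$, Lemma~\ref{lem:couple} and H\"older's inequality give
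\[
|P^1f(z)-P^1f(z')|\le C_u(\ve^\alpha+\ve^{1/2})\rho^\alpha[f]_\alpha+C_{u,\ve}\,\rho^{1/2}[f]_0,
\]
and we take $\ve$ small. If $\rho>\rho_0$, the bound $[P^1f]_0\le C[f]_0$ suffices. This proves \eqref{eq:df}.

It remains to show that $[P^nf]_0\le Ce^{-cn}[f]_\alpha$, since iterating \eqref{eq:df} then gives the result. Normalize $[f]_\alpha=1$ and $f(z_\star)=0$, so that $|f|\le CV$. For large $r$ and a large constant $C'$, let $\tilde f$ be the function
\[
z\mapsto\inf_{U(z')\le r}\big(f(z')+e^{C'r}\dist(z,z')\big),
\]
truncated at $\pm Ce^{\eta r}$. On $\{U\le r\}$ we have $|f-\tilde f|\le e^{-\eta r}$. Elsewhere $|f-\tilde f|\le CV\le Ce^{-\eta r}V^2$. For $n$ with $2\gamma^n\le1$, \eqref{eq:mixU} now gives
\[
|P^nf(z)-\mu(\tilde f)|\le CV(z)\big(e^{C'r-cn}+e^{-\eta r}\big).
\]
Take for $r$ a small multiple of $n$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

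\subsection{The Furstenberg--Khasminskii formula and the central limit theorem}

\begin{proof}[Proof of Corollary~\ref{cor}]
By the Markov property at time one, we may start in $\mX_\star$, with $\|\zeta_0\|=1$. Let $g(z)=\EE_z\log\|\zeta_1\|$ and $\lambda=\mu(g)$. By stationarity, $\lambda$ equals the integral in the statement, which is finite because $U$ has all moments.

By Lemma~\ref{lem:lip} and Proposition~\ref{prop:drift}, $|g|\le CU^q$. Distinguishing the cases $y\le r$ and $y>r$, they also give, for every $r\ge1$,
\[
|g(z)-g(z')|\le e^{Cr^q}\dist(z,z')+Ce^{-cr}\qquad\text{on }\{U\le r\}.
\]
So $g$ is continuous on the sublevel sets of $U$. Approximate $g$ by a truncated infimal convolution as above, with $r$ a small power of $n$. Then \eqref{eq:mixU} and the moments of $U(z_n)$ give $|P^ng-\lambda|\le CU^Cn^{-2}$. Hence
\[
\chi=\sum_{n\ge0}(P^ng-\lambda)
\]
converges, and $|\chi|\le CU^C$. If $z$ converges within a sublevel set, then $z_n$ converges pathwise in $H^4\times H^1$ for $n\ge1$. By uniform integrability, each $P^ng$ is continuous on sublevel sets, and so is $\chi$.

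The variables
\[
D_k=\log\frac{\|\zeta_{k+1}\|}{\|\zeta_k\|}-\lambda+\chi(z_{k+1})-\chi(z_k)
\]
are martingale differences, and all their moments are bounded uniformly in $k$. So are the moments of $\chi(z_k)$, and of the oscillation of $\log\|\zeta\|$ on $[k,k+1]$. The strong law for martingales gives $t^{-1}\log\|\zeta_t\|\to\lambda$ almost surely.

The conditional variance of $D_k$ is $v(z_k)$, where $v(z)=\EE_zD_0^2$. This function grows polynomially in $U$ and is continuous on its compact sublevel sets. For bounded Lipschitz $f$, \eqref{eq:mixU} gives $n^{-1}\sum_{k<n}f(z_k)\to\mu(f)$ in $L^2$. By approximation, the same holds for $v$ in $L^1$. The martingale central limit theorem \cite[Corollary~3.1]{HH} then gives the Gaussian limit, with $\mathsf v=\mu(v)$.

It remains to show that $\lambda=\lambda_1$. Let $w$ be stationary. Clearly $\lambda_1\ge\lambda>-\infty$. The operator $S_1$ is compact, and $\log^+\|S_1\|\le C\int_0^1\|w\|_{H^1}^2$ is integrable. By Ruelle's multiplicative ergodic theorem \cite{Ruelle}, the vectors with growth rate less than $\lambda_1$ almost surely form a proper closed subspace. Almost surely, every vector of a fixed countable dense subset of $\mH\setminus\{0\}$ has growth rate $\lambda$. These vectors cannot all lie in that subspace, so $\lambda=\lambda_1$.
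\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BT} C.~Bardos and L.~Tartar, \emph{Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines}, Arch. Rational Mech. Anal. \textbf{50} (1973).
\bibitem{CC} R.~Chemnitz and D.~Chemnitz, \emph{Mixing at the Batchelor scale for white-in-time flows}, preprint.
\bibitem{Fabre} C.~Fabre, \emph{Uniqueness results for Stokes equations and their consequences in linear and nonlinear control problems}, ESAIM Control Optim. Calc. Var. \textbf{1} (1996), 267--302.
\bibitem{FL} C.~Fabre and G.~Lebeau, \emph{Prolongement unique des solutions de l'\'equation de Stokes}, Comm. Partial Differential Equations \textbf{21} (1996).
\bibitem{FS} P.~Friz and A.~Shekhar, \emph{Doob--Meyer for rough paths}, Bull. Inst. Math. Acad. Sin. \textbf{8} (2013).
\bibitem{HM06} M.~Hairer and J.~C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006).
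\bibitem{Harris} M.~Hairer and J.~C. Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, Progr. Probab. \textbf{63}, Birkh\"auser, 2011.
\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv:2411.10419.
\bibitem{HR} M.~Hairer and T.~Rosati, \emph{Spectral gap for projective processes of linear SPDEs}, Commun. Amer. Math. Soc. (2025).
\bibitem{HH} P.~Hall and C.~C. Heyde, \emph{Martingale limit theory and its application}, Academic Press, 1980.
\bibitem{Kuksin} S.~Kuksin, \emph{Diffeomorphisms of function spaces corresponding to quasilinear parabolic equations}, Mat. Sb. \textbf{117} (1982).
\bibitem{KNS} S.~Kuksin, V.~Nersesyan and A.~Shirikyan, \emph{Exponential mixing for a class of dissipative PDEs with bounded degenerate noise}, Geom. Funct. Anal. \textbf{30} (2020).
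\bibitem{KS} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of two-dimensional turbulence}, Cambridge University Press, 2012.
\bibitem{LLL} Z.~Lian, R.~Liu and K.~Lu, \emph{Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise}, arXiv:2608.18075.
\bibitem{LLS} R.~Liu, K.~Lu and L.~Shi, \emph{Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise}, arXiv:2609.08645.
\bibitem{MP} J.~C. Mattingly and \'E.~Pardoux, \emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation}, Comm. Pure Appl. Math. \textbf{59} (2006).
\bibitem{NSV} F.~Nazarov, M.~Sodin and A.~Volberg, \emph{Local dimension-free estimates for volumes of sublevel sets of analytic functions}, Israel J. Math. \textbf{133} (2003).
\bibitem{PR} S.~Punshon-Smith and T.~Rosati, \emph{Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations}, arXiv:2609.01697.
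\bibitem{Rowan} K.~Rowan, \emph{Superexponential dissipation enhancement on $\mathbb T^d$}, preprint, 2025.
\bibitem{Ruelle} D.~Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. \textbf{115} (1982).
\bibitem{SS} J.-C. Saut and B.~Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations \textbf{66} (1987).
\bibitem{Stacy} D.~Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.
\end{thebibliography}

\end{document}
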